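# First-order Lower Bounds without the Oracle: The Communication Complexity of Saddle Points and Zero-sum Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds for saddle point problems are usually proved against a fixed oracle, and they can depend heavily on its details. For example, Hadiji, Sachs, van Erven and Koolen showed that one exact first-order query identifies any game with rational payoffs. We ask which barriers remain when there is no oracle: two parties each know half of the problem and may exchange arbitrary messages. We prove that, on a natural random instance in dimension $d$, every protocol advances no faster than a Krylov method making $O(1)$ steps per $d$ bits. Three lower bounds follow, for randomized protocols with any number of rounds, in dimension polynomial in the other parameters.

- Quadratic problems with condition number $\kappa$ need $\Omega(d\sqrt\kappa\log(1/\varepsilon))$ bits.
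- Bilinear saddle point problems on Euclidean balls need $\Omega(d/\varepsilon)$ bits.
- An $\varepsilon$-Nash equilibrium of a $K\times K$ zero-sum game needs $\tilde\Omega(\sqrt K/\varepsilon)$ bits over a polynomial range of $\varepsilon$, even for payoffs in a finite alphabet. This is superlinear in $K$.

The first two bounds are tight up to one logarithmic factor. Thus accelerated and extragradient methods are nearly optimal among all two-party protocols, with no assumption on how iterates or messages are formed.

## 1 Introduction

Consider the problem
$$\min_{z\in\mathcal Z}\max_{w\in\mathcal W} f(z,w)$$
with $f$ convex-concave. Its difficulty is traditionally measured by the number of gradient queries needed to reach duality gap $2\varepsilon$. Hadiji et al. [1] began the study of this number for zero-sum matrix games, where $f(p,q)=p^\top Mq$ on two simplices. The answer is now known to be $\varepsilon^{-2/3}$ up to logarithmic factors, for sufficiently many actions [2, 3, 4].

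Their paper also shows how much such an answer depends on the model. Lower bounds for entry queries and best-response queries say nothing about first-order queries. First-order lower bounds disappear when the payoffs lie in a known countable set [1, Theorem 4]. The same paper asks whether the standard uncoupled dynamics are the best possible. One would like bounds that describe the problem itself, whatever the means of access. We therefore split the data between two parties and ask:

> *How many bits must two parties exchange to find an approximate saddle point, if they may send anything they like?*

A first-order method sends about $d$ numbers per iteration. A general protocol can also send sketches, preconditioners, hashes, or solutions of local subproblems. For convex minimization the question goes back to Tsitsiklis and Luo [5]. To our knowledge, no lower bound for unrestricted protocols was known to grow polynomially with the condition number.

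### 1.1 Contributions

**A speed limit for all protocols.** Let the parties hold independent random orthogonal $m\times m$ matrices $U$ and $V$, and fix a unit vector $b$. After $\ell$ bits of communication, their output is almost orthogonal to $(VU)^jb$ once $j$ exceeds a constant times $\ell/m$, plus a logarithmic term (Theorem 7). Classical lower bounds obtain this kind of conclusion from a span assumption. We derive it from a count of bits.

**Nearly tight bounds on Euclidean domains.** Quadratic problems need $\Omega(d\sqrt\kappa\log(1/\varepsilon))$ bits (Theorem 8). Bilinear problems on balls need $\Omega(d/\varepsilon)$ bits (Theorem 10). The first bound applies to all finite-precision uncoupled dynamics in games with private quadratic costs.

**Matrix games.** Zero-sum games need $\Omega(\sqrt K/(\varepsilon\log K))$ bits when $K^{-4/7}\le\varepsilon\le K^{-1/2}\log^{-3}K$ (Theorem 11). Hence streaming algorithms with nearly linear memory need polynomially many passes (Corollary 12). We have no matching upper bound in this case.

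### 1.2 Related Work on Lower Bounds

The existing techniques that we know of have one of three limitations:

- They restrict the algorithm, through an oracle or a span assumption.
- They give roughly the cost of writing down the solution.
- They need exact answers, or allow arbitrarily bad conditioning.

**First-order query complexity.** The Euclidean rates are established in [6, 7, 8, 9]. Randomized matrix-vector lower bounds for linear systems appear in [10, 11, 12], and Chewi et al. [13] reduce adaptive matrix-vector algorithms to block Krylov methods. For matrix games, Kornowski and Shamir [3] prove $\tilde\Omega(\varepsilon^{-2/3})$ for deterministic algorithms, and Wu and Fang [4] extend this to randomized ones. Tsuchiya [14] proves a deterministic $\Omega(\log K)$ bound at constant accuracy. These arguments use the linearity of the oracle's answers.

**Distributed optimization.** The closest work is by Arjevani and Shamir [15]. They prove that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds are needed when iterates are formed by a prescribed family of operations. For unrestricted protocols they treat a single round. Scaman et al. [16] give black-box bounds on networks. Our instance is a rotated version of Nesterov's chain [7], with alternate links given to the two parties as in [15]. For unrestricted two-party protocols, the bounds of [5, 17] are of order $d$ times a logarithm.

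**Linear algebra and general-sum games.** Communication bounds quadratic in the dimension are known for exact linear algebra and linear programming, with no control on conditioning; see [18, 19]. Göös and Rubinstein [20] prove a nearly quadratic bound for approximate Nash equilibria of general-sum games, which is a non-convex problem.

#### 1.2.1 Other Related Work

Our proof uses three known ideas. Lemma 1 is the level-one inequality [21] for the orthogonal group. Lemma 3 reveals extra information to restore regularity, as in correlation rounding [22, 23] and the density-restoring partitions used in lifting theorems [24]. Lemma 6 rests on the classical growth bound for Fredholm minors [25]. The new step is to track traces of products of the two parties' conditional means (Lemmas 4 and 5).

## 2 Setting and Notation

**General notation.** We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm. For matrices, $\langle A,B\rangle=\operatorname{tr}A^\top B$. A *contraction* is a matrix with operator norm at most one. Logarithms are natural. The gap of a pair is $\max_w f(\hat z,w)-\min_z f(z,\hat w)$.

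**Communication model and objectives.** Alice and Bob have private inputs, shared randomness and unlimited computing power. They exchange at most $\ell$ bits, and the transcript determines who speaks next. At the end, one of them outputs an answer that depends on that party's input and the transcript. All maps are measurable. A protocol solves a problem if it succeeds with probability at least $2/3$ on every input.

We study three problems.

- **Quadratic$(d,\kappa,\varepsilon)$.** Alice holds $A$ and Bob holds $B$, both symmetric $d\times d$ matrices with $I\preceq A,B\preceq\kappa I$. A vector $c$ is public. They must find $\hat z$ with $\|\hat z-z^\star\|\le\varepsilon\|z^\star\|$, where $z^\star$ minimizes $\frac12z^\top(A+B)z-c^\top z$. Equivalently, $z^\star$ is the minimizer's equilibrium strategy in
$$f(z,w)=\tfrac12z^\top Az-c^\top z+z^\top w-\tfrac12w^\top B^{-1}w.\tag{1}$$
- **Ball$(d,\varepsilon)$.** Each party holds half the rows of a $d\times d$ contraction $M$. A vector $c$ with $\|c\|\le1$ is public. They must reach gap $2\varepsilon$ for $f(z,w)=w^\top Mz-c^\top z$ on two unit balls.
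- **Game$(K,\varepsilon)$.** Each party holds half the columns of $M\in[-1,1]^{K\times K}$. They must reach gap $2\varepsilon$ for $f(p,q)=p^\top Mq$ on two simplices.

Our lower bounds use only the minimizer's part of the output.

## 3 Upper Bounds

We record what standard methods achieve. The unit ball of $\mathbb R^d$ contains an $\eta$-net of size at most $(3/\eta)^d$, so a vector can be sent to relative precision $\eta$ with $O(d\log(1/\eta))$ bits.

**Quadratics.** Chebyshev iteration uses $O(\sqrt\kappa\log(1/\varepsilon))$ products with $A+B$, and it tolerates errors that are polynomially small in $\varepsilon/\kappa$. This gives $O(d\sqrt\kappa\log(1/\varepsilon)\log(\kappa/\varepsilon))$ bits.

**Balls.** The extragradient method [26] uses $O(1/\varepsilon)$ products, each to precision $O(\varepsilon)$. This gives $O((d/\varepsilon)\log(1/\varepsilon))$ bits.

**Games.** Sending the rounded matrix takes $O(K^2\log(1/\varepsilon))$ bits. The method of Karmarkar, O'Carroll and Sidford [2] exchanges $\tilde O(K\varepsilon^{-2/3})$ real numbers.

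## 4 A New Lower Bound on the Communication Complexity of Saddle Points

### 4.1 Overview and Notation

Alice receives $U$ and Bob receives $V$, independent and Haar distributed on the orthogonal group $O(m)$. Fix a unit vector $b$, and put
$$W=VU,\qquad v_j=W^jb\quad(j\in\mathbb Z).$$
By fixing the shared randomness, it suffices to study deterministic protocols on this distribution.

The inputs that produce a given transcript form a rectangle $\mathcal A\times\mathcal B$, so $U$ and $V$ remain conditionally independent. We ignore rectangles of probability zero. We summarize a transcript by
$$\bar U=\mathbb E[U\mid\mathcal A],\qquad \bar V=\mathbb E[V\mid\mathcal B],\qquad Q=\bar V\bar U,\qquad S=\|\bar U\|_F^2+\|\bar V\|_F^2 .$$
The matrices $\bar U,\bar V,Q$ are contractions, and they are initially zero. They take the place of the span of past queries in [1].

**Structure of the proof.** Think of $Q$ as the publicly known part of $W$.

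- Increasing $S$ by one costs $\Omega(m)$ bits.
- This alone is not enough. A rank-one $Q$ with an eigenvalue near one would carry information arbitrarily far along the chain $(v_j)$.
- We show that a protocol cannot create such a cycle: the traces $\operatorname{tr}Q^j$ stay near zero.
- A contraction with small traces and nuclear norm at most $S$ has negligible powers beyond order $O(S)$.

All proofs are in the appendices.

### 4.2 Proof: Protocols Advance Slowly

**Step I: Making the protocol regular.** We first relate $S$ to the size of the rectangle.

**Lemma 1.** *For every rectangle, $S\le\frac6m\log\frac1{\mathbb P(\mathcal A\times\mathcal B)}$.*

A conditional law can have a small mean and still be concentrated near a short list of candidates, for instance after a hash has been sent. We remove this possibility.

**Definition 2.** Let $\gamma=48/m$. The set $\mathcal A$ is *regular* if $\operatorname{Var}(\langle A,U\rangle\mid\mathcal A)\le\gamma\|A\|_F^2$ for every matrix $A$. Regularity of $\mathcal B$ is defined in the same way.

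Initially the variance is $\|A\|_F^2/m$, so both sets are regular. We modify the protocol as follows. After each of her bits, and for as long as her set is not regular, Alice takes a matrix $A$ with $\|A\|_F=1$ and $v=\operatorname{Var}(\langle A,U\rangle\mid\mathcal A)>\gamma$. She selects $A$ by a fixed public rule, and *announces* the integer nearest to $\langle A,U-\bar U\rangle/\sqrt v$. Bob does the same after each of his bits. The original protocol ignores these announcements.

A *step* consists of one original bit and the announcements that follow it. Let $\mathcal F_t$ be generated by the first $t$ steps, and index $\bar U,\bar V,Q,S$ accordingly.

**Lemma 3.** *Almost surely every step ends, leaving both sets regular. Moreover, $\mathbb ES_t\le9t/m$ for all $t$.*

The sequences $\bar U_t$ and $\bar V_t$ are martingales, and $S_t$ is a submartingale. Between times $t$ and $t+1$, only the speaker's mean changes. Denote its increment by $\Delta_t$. Then $\mathbb E\sum_{t<t'}\|\Delta_t\|_F^2=\mathbb ES_{t'}$.

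**Step II: New information does not close cycles.** For the next two lemmas, fix the following data:

- times $t_-\le t_+$;
- a number $B\ge\max\{1,\mathbb ES_{t_+}\}$;
- an $\mathcal F_{t_-}$-measurable vector $x$ with $\|x\|\le1$.

Let $\tau$ be the first $t\in[t_-,t_+]$ with $S_t>B$, or $t_+$ if there is none. For an $m\times m$ matrix $X$, let $X^{\uparrow}$ be $X$ with the extra row $x^\top$, and let $X^{\to}$ be $X$ with the extra column $b$. Set
$$\zeta_t=\begin{cases}\|\bar V_t^{\uparrow}\Delta_t\bar V_t^{\to}\|_F&\text{if Alice speaks},\\ \|\bar U_t^{\uparrow}\Delta_t\bar U_t^{\to}\|_F&\text{if Bob speaks}.\end{cases}$$
This measures the part of the new information that joins two directions already exposed by the listener.

**Lemma 4.** $\;\mathbb E\sum_{t_-\le t<\tau}\zeta_t^2\le960B^2/m$.

The bound does not depend on the number of steps. This is what allows an unlimited number of rounds.

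**Lemma 5.** *Let $F_t=\operatorname{tr}Q_t^j$ with $j\ge2$, or $F_t=x^\top Q_t^jb$ with $j\ge1$. Then*
$$\mathbb E|F_\tau-F_{t_-}|\le62\,j^2B^{3/2}/\sqrt m .$$

**Step III: Conclusion.** The remaining ingredient is deterministic.

**Lemma 6.** *Let $Q$ be a contraction, $n\ge1$, and $s=\sum_{j=2}^n|\operatorname{tr}Q^j|/j$. Then*
$$\|Q^n\|\le\exp(2e\|Q\|_*-n)+e^s-1 .$$

We apply Lemma 5 twice. Applied to traces, and combined with Lemma 6, it shows that $Q^n$ is small when the protocol ends. We then let the parties continue and compute the chain $(v_j)$. The second application shows that this continuation barely changes $x^\top Q^jb$, where $x$ is the output.

**Theorem 7.** *There is an absolute constant $C$ with the following property. Let $\theta\in(0,1/4]$, and let the positive integers $n\le J$ satisfy*
$$m\ge CJ^{10}\theta^{-3},\qquad n\ge C\big(\ell/m+\log(J/\theta)\big).\tag{2}$$
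*For every deterministic $\ell$-bit protocol with output $\hat x\in\mathbb R^m$, with probability at least $9/10$,*
$$\sum_{j=n}^J|\langle\hat x,v_j\rangle|\le\theta\|\hat x\|\qquad\text{and}\qquad\sum_{j=1}^J|\langle b,v_j\rangle|\le\theta .\tag{3}$$

Since $\langle v_i,v_j\rangle=\langle b,v_{|i-j|}\rangle$, the second inequality and Gershgorin's theorem give
$$\Big\|\sum_j\alpha_jv_j\Big\|^2\le\frac32\sum_j\alpha_j^2\tag{4}$$
whenever $(\alpha_j)$ is supported on $J+1$ consecutive integers.

### 4.3 Proof: Problems with Curvature

For suitable matrices $A$ and $B$ built from $U$ and $V$, the solution contains the block $\sum_j\rho^{|j|}v_j$, with $1-\rho\approx4/\sqrt\kappa$. Theorem 7 prevents a short protocol from approximating its tail.

**Theorem 8.** *There are absolute constants $\kappa_0,\varepsilon_0>0$ such that, for $\kappa\ge\kappa_0$, $\varepsilon\le\varepsilon_0$ and $d\ge\kappa^6\varepsilon^{-4}$, every protocol for* Quadratic$(d,\kappa,\varepsilon)$ *uses $\Omega(d\sqrt\kappa\log(1/\varepsilon))$ bits.*

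In the game (1), the minimizer's incentives depend only on $A$, and the maximizer's only on $B$. Uncoupled dynamics are then communication protocols, as in [27]. If plays are described by $\beta$ bits per coordinate, all such dynamics need $\Omega(\sqrt\kappa\log(1/\varepsilon)/\beta)$ rounds. This includes dynamics that use their plays to send signals.

### 4.4 Proof: Bilinear Problems and Matrix Games

For an integer $N\ge4$, define the linear map $E:\mathbb R^{2m}\to\mathbb R^{3m}$ and a point $z^\circ$ by
$$E(x,y)=(Ux-y,\;Vy-x,\;x/N),\qquad x^\circ=\sum_{|j|<N}\Big(1-\frac{|j|}N\Big)v_j,\qquad z^\circ=(x^\circ,Ux^\circ).$$
Alice knows the first and third blocks of $E$, and Bob knows the second.

**Lemma 9.** *Let $\hat z=(\hat x,\hat y)$. Suppose that (3) holds with $J=2N$, $\theta=1/N$ and $1\le n\le N$. Then*
$$\langle b,x^\circ\rangle\ge\tfrac12,\qquad\|z^\circ\|\le2\sqrt N,\qquad\|Ez^\circ\|\le3/\sqrt N,\qquad\langle b,\hat x\rangle\le3\sqrt n\,\|E\hat z\| .$$

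Thus the ratio $\langle b,x\rangle/\|Ez\|$ can be of order $\sqrt N$, but a short protocol reaches only order $\sqrt n$. Both remaining theorems turn this difference into a duality gap.

**Theorem 10.** *For sufficiently small $\varepsilon$ and $d\ge\varepsilon^{-14}$, every protocol for* Ball$(d,\varepsilon)$ *uses $\Omega(d/\varepsilon)$ bits.*

**Theorem 11.** *For sufficiently large $K$ and $K^{-4/7}\le\varepsilon\le K^{-1/2}\log^{-3}K$, every protocol for* Game$(K,\varepsilon)$ *uses*
$$\Omega\Big(\frac{\sqrt K}{\varepsilon\log K}\Big)$$
*bits. This holds even if all entries are integer multiples of $1/K$.*

A streaming algorithm with $P$ passes and $s$ bits of memory gives a protocol with $2Ps$ bits, since the parties can pass its memory back and forth.

**Corollary 12.** *Consider randomized algorithms that read the columns of a $K\times K$ game in a stream. With $\tilde O(K)$ bits of memory, reaching gap $2K^{-4/7}$ requires $\tilde\Omega(K^{1/14})$ passes.*

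The same bound applies to the number of calls to any oracle that the parties can implement with $\tilde O(K)$ bits per call. Examples are finite-precision first-order queries, row and column queries, and batches of $K$ finite-precision linear measurements.

### 4.5 Potential Improvement and Discussion

We have not optimized the exponents in (2). The proof does, however, need the dimension to exceed a power of the chain length, because Lemma 5 bounds second-order terms in absolute value.

This restriction matters most for matrix games. The expression $\sqrt K/\varepsilon$ meets both $K^2$ and $K\varepsilon^{-2/3}$ at $\varepsilon=K^{-3/2}$. Extending Theorem 11 that far would show that none of the oracles above improves on the exponent $2/3$. We were unable to prove this extension.

## 5 Discussion: Future Work and Conclusion

The classical rates $\sqrt\kappa\log(1/\varepsilon)$ and $1/\varepsilon$ persist when the first-order oracle is replaced by unrestricted communication. The proof tracks two conditional means and shows that their product stays nearly nilpotent. It also gives a lower bound for matrix games over a finite alphabet, where the exact first-order model admits none.

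Natural next questions are the regime in which the chain length is comparable to the dimension, and the dependence on the number of parties.

**Limitations.** All results require the dimension to be polynomially large. Theorems 8 and 10 leave one logarithmic factor open, namely the number of bits per coordinate. Theorem 11 covers a limited range of accuracies and does not determine the communication complexity of matrix games.

## A Proofs for Section 4.2

**Proof of Lemma 1.** Let $G$ be a standard Gaussian $m\times m$ matrix with polar decomposition $G=U|G|$. The factor $U$ is Haar distributed and independent of $|G|$. By rotation invariance, $\mathbb E|G|=\mu I$ for some $\mu>0$.

We have $\mathbb E\operatorname{tr}|G|^2=m^2$ and $\mathbb E\operatorname{tr}|G|^4=m^2(2m+1)\le3m^3$. Hölder's inequality gives $m\mu\ge m^3/\sqrt{3m^3}$, so $\mu^2\ge m/3$. Since $\mathbb E[G\mid U]=\mu U$, Jensen's inequality yields
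$$\mathbb Ee^{\langle A,U\rangle}\le\mathbb Ee^{\langle A,G\rangle/\mu}\le e^{3\|A\|_F^2/(2m)} .$$
Another application of Jensen's inequality gives $\mathbb P(\mathcal A)e^{\langle A,\bar U\rangle}\le\mathbb Ee^{\langle A,U\rangle}$. Taking $A=m\bar U/3$, we obtain $\frac m6\|\bar U\|_F^2\le\log(1/\mathbb P(\mathcal A))$. Add the corresponding inequality for $\bar V$. ∎

**Proof of Lemma 3.** Consider an announcement by Alice, and condition on the transcript before it. Let $X=\langle A,U-\bar U\rangle$, so that $\mathbb EX=0$ and $\mathbb EX^2=v>\gamma$. Let $Z$ be the announced integer, which takes finitely many values.

We have $\mathbb E|Z|\le3/2$. Comparing with the distribution $2^{-|z|}/3$ on $\mathbb Z$, the entropy of $Z$ is at most $\log3+\frac32\log2<3$.

If $\Delta$ is the resulting change in $\bar U$, then $\langle A,\Delta\rangle=\mathbb E[X\mid Z]$. The expected increase in $S$ is therefore
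$$\mathbb E\|\Delta\|_F^2\ge v-\mathbb E\big(X-\mathbb E[X\mid Z]\big)^2\ge v-\mathbb E\big(X-\sqrt vZ\big)^2\ge\frac{3v}4\ge\frac{36}m .$$
The same holds for Bob. Original bits do not decrease $S$ in expectation.

Run the first $t$ steps, but stop after at most $k$ messages in total. Let $\nu$ be the expected number of announcements made. By the chain rule, the stopped transcript has entropy at most $t\log2+3\nu$. Lemma 1 gives
$$\frac{36\nu}m\le\mathbb ES\le\frac6m(t\log2+3\nu).$$
Hence $\nu\le(t\log2)/3$ and $\mathbb ES\le12t\log2/m\le9t/m$.

Now let $k\to\infty$. The expected number of announcements is finite, so every step ends almost surely. The bound on $\mathbb ES_t$ follows by bounded convergence. A step leaves the speaker's set regular by construction, and does not change the listener's set. ∎

**Proof of Lemma 4.** We bound the contribution of Alice's steps. At time $t$, let $\tilde U=U-\bar U_t$, with its conditional law given $\mathcal F_t$. For matrices that depend on $\tilde U$, write $\|X\|_t^2=\mathbb E\|X\|_F^2$, where the expectation is over $\tilde U$ only. Let $\langle\cdot,\cdot\rangle_t$ be the associated inner product. Applying regularity to each entry gives, for fixed matrices $P$ and $R$,
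$$\|P\tilde UR\|_t\le\sqrt\gamma\,\|P\|_F\|R\|_F .\tag{5}$$

Define $\Psi_t=\|\bar V_t^{\uparrow}\tilde U\bar V_t^{\to}\|_t^2$ if $S_u\le B$ for all $u\in[t_-,t]$, and $\Psi_t=0$ otherwise. In the first case, $\bar V_t^{\uparrow}$ and $\bar V_t^{\to}$ have squared Frobenius norm at most $B+1\le2B$. So $0\le\Psi_t\le4\gamma B^2$. Fix $t<\tau$.

*Alice speaks.* Then $\bar V$ is unchanged, and the law of total variance gives
$$\mathbb E[\Psi_{t+1}+\zeta_t^2\mid\mathcal F_t]\le\Psi_t .$$

*Bob speaks.* Then the conditional law of $U$ is unchanged. Write $P=\bar V_t^{\uparrow}$ and $R=\bar V_t^{\to}$, and let $P+P'$ and $R+R'$ be their new values. Both $P'$ and $R'$ equal $\Delta_t$ padded with zeros. Put
$$X=P\tilde UR,\qquad Y=P'\tilde UR+P\tilde UR',\qquad Z=P'\tilde UR' .$$
By (5),
$$\|X\|_t\le2\sqrt\gamma B,\qquad\|Y\|_t^2\le8\gamma B\|\Delta_t\|_F^2,\qquad\|Z\|_t\le\sqrt\gamma\|\Delta_t\|_F^2 .$$
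We claim that
$$\Psi_{t+1}\le\Psi_t+2\langle X,Y\rangle_t+12\gamma B\|\Delta_t\|_F^2 .\tag{6}$$

If $S_{t+1}>B$, the left side is zero and the right side is at least $\|X+Y\|_t^2\ge0$.

Otherwise, write $Y+Z=P'\tilde U(R+R')+P\tilde UR'$. Then (5) gives $\|Y+Z\|_t^2\le8\gamma B\|\Delta_t\|_F^2$. Also $2\langle X,Z\rangle_t\le4\gamma B\|\Delta_t\|_F^2$. Expanding $\Psi_{t+1}=\|X+Y+Z\|_t^2$ proves (6).

The term $\langle X,Y\rangle_t$ is linear in $\Delta_t$, so it has conditional mean zero. Summing over $t_-\le t<\tau$ gives
$$\mathbb E\sum_{\text{Alice}}\zeta_t^2\le4\gamma B^2+12\gamma B\;\mathbb E\sum_{\text{Bob}}\|\Delta_t\|_F^2 .$$
Add the symmetric inequality and use $\mathbb E\sum_t\|\Delta_t\|_F^2\le B$. The total is at most $20\gamma B^2=960B^2/m$. ∎

**Proof of Lemma 5.** Fix $t_-\le t<\tau$ and suppose Alice speaks; the other case is symmetric. The word $(\bar V\bar U)^j$ contains $j$ occurrences of $\bar U$. Telescoping twice gives $F_{t+1}-F_t=\Lambda_t+\Gamma_t$, where:

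- $\Lambda_t$ is a sum of $j$ terms. In each, one occurrence is $\Delta_t$ and the others are $\bar U_t$.
- $\Gamma_t$ is a sum of $\binom j2$ terms. In each, two occurrences are $\Delta_t$ and every other one is $\bar U_t$ or $\bar U_{t+1}$.

In any term, take one occurrence of $\Delta_t$ together with its two neighbours. Each neighbour is $\bar V_t$, $x^\top$ or $b$. For a trace, neighbours are read cyclically, and they are distinct factors because $j\ge2$. The resulting product is a submatrix of $\bar V_t^{\uparrow}\Delta_t\bar V_t^{\to}$, so its Frobenius norm is at most $\zeta_t$.

For $F_t=x^\top Q_t^jb$, bound the remaining factors in operator norm. For a trace, apply Cauchy–Schwarz in the Frobenius inner product. The remaining product then consists of contractions and either a factor $\bar U_t$, with $\|\bar U_t\|_F\le\sqrt B$, or the second $\Delta_t$. In both cases,
$$|\Lambda_t|\le j\sqrt B\,\zeta_t,\qquad|\Gamma_t|\le j^2\zeta_t\|\Delta_t\|_F .$$

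The $\Lambda_t$ are martingale differences. By their orthogonality, Cauchy–Schwarz and Lemma 4,
$$\mathbb E|F_\tau-F_{t_-}|\le(j+j^2)\sqrt B\,\Big(\mathbb E\sum_t\zeta_t^2\Big)^{1/2}\le62j^2B^{3/2}/\sqrt m .\qquad∎$$

**Proof of Lemma 6.** Consider the entire matrix function
$$A(z)=e^{z\operatorname{tr}Q}\operatorname{adj}(I-zQ)=\sum_iA_iz^i .$$
The norm of the adjugate is a product of all but one of the singular values of $I-zQ$. By Weyl's inequality, $\sigma_i(I-zQ)\le1+|z|\sigma_i(Q)$. Hence $\|A(z)\|\le\exp(2|z|\|Q\|_*)$. Cauchy's estimate on the circle $|z|=e$ gives $\|A_n\|\le\exp(2e\|Q\|_*-n)$.

For $|z|<1$ we also have $A(z)=D(z)\sum_{i\ge0}z^iQ^i$, where
$$D(z)=e^{z\operatorname{tr}Q}\det(I-zQ)=\exp\Big(-\sum_{j\ge2}\frac{z^j}j\operatorname{tr}Q^j\Big)=1+\sum_{i\ge1}D_iz^i .$$
For $i\le n$, the number $|D_i|$ is at most the $i$-th coefficient of $\exp(\sum_{j=2}^nz^j|\operatorname{tr}Q^j|/j)$. So $\sum_{i=1}^n|D_i|\le e^s-1$. The result follows from $Q^n=A_n-\sum_{i=1}^nD_iQ^{n-i}$ and $\|Q\|\le1$. ∎

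**Proof of Theorem 7.** Normalize $\hat x$ to unit length unless it is zero, and pad the protocol to exactly $\ell$ bits. Let $\eta=\theta/(10J^2)$, and fix an $\eta$-net inside the unit ball. A net point is described by $h=\lceil m\log_2(3/\eta)\rceil$ bits.

Extend the protocol in two stages.

1. The party holding $\hat x$ sends a net point $x$ within distance $\eta$ of it. This ends at time $t_0=\ell+h$.
2. Put $u_0=b$. For $i=0,\dots,J-1$, Alice sends a net point $u_{2i+1}$ within $\eta$ of $Uu_{2i}$. Bob then sends a net point $u_{2i+2}$ within $\eta$ of $Vu_{2i+1}$. This ends at time $t_1=t_0+2Jh$.

Regularize the extended protocol, and put $B_i=900t_i/m$ for $i=0,1$. By Lemma 3 and Doob's inequality, each event $\{\max_{t\le t_i}S_t>B_i\}$ has probability at most $1/100$.

We have $B_0=O(\ell/m+\log(J/\theta))$ and $B_1=O(J\log(J/\theta))$. Since $\log^3(J/\theta)=O(J/\theta)$, taking $C$ large in (2) ensures that
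$$n\ge3B_0+\log(10J/\theta),\qquad\xi:=6200J^3B_1^{3/2}/\sqrt m\le\theta/10 .$$

*Up to time $t_0$.* Apply Lemma 5 to the traces on $[0,t_0]$, with $B=B_0$ and the zero vector in place of $x$. Recall that $Q_0=0$. By Markov's inequality, outside an event of probability $2/100$,
$$S_{t_0}\le B_0,\qquad s:=\sum_{j=2}^n\frac{|\operatorname{tr}Q_{t_0}^j|}j\le\frac{6200n^2B_0^{3/2}}{\sqrt m}\le\frac\xi J .$$
Since $\|Q_{t_0}\|_*\le\|\bar V_{t_0}\|_F\|\bar U_{t_0}\|_F\le B_0/2$, Lemma 6 gives $\|Q_{t_0}^n\|\le\theta/(10J)+2s$. Therefore
$$\sum_{j=n}^J|x^\top Q_{t_0}^jb|\le3\theta/10 .\tag{7}$$

*From $t_0$ to $t_1$.* Apply Lemma 5 to $x^\top Q_t^jb$, with $B=B_1$. Outside another event of probability $2/100$,
$$\sum_{j=1}^J|x^\top Q_{t_1}^jb-x^\top Q_{t_0}^jb|\le\xi\le\theta/10 .\tag{8}$$

*At time $t_1$.* Every matrix in Alice's set maps $u_{2i}$ to within $\eta$ of $u_{2i+1}$. By convexity, so does $\bar U_{t_1}$. The analogous statement holds for Bob. All these matrices are contractions, so both $Q_{t_1}^jb$ and $v_j$ lie within $2j\eta$ of $u_{2j}$. Hence
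$$\sum_{j=1}^J|\langle\hat x,v_j\rangle-x^\top Q_{t_1}^jb|\le J(\eta+4J\eta)\le\theta/2 .\tag{9}$$
Inequalities (7)–(9) give the first part of (3).

For the second part, consider the separate protocol that consists only of stage 2, with $x=\hat x=b$ and $t_0=0$. Here $Q_{t_0}=0$, so (8) and (9) give $\sum_{j=1}^J|\langle b,v_j\rangle|\le\theta$ outside an event of probability $2/100$. The total failure probability is at most $6/100$. ∎

## B Proofs for Sections 4.3 and 4.4

In each reduction, Alice builds her input from $U$ and Bob builds his from $V$. We fix the shared randomness so that the protocol succeeds with probability at least $2/3$ over $(U,V)$. If (2) holds, success and (3) then occur together with probability greater than $1/2$.

**Proof of Theorem 8.** Let $m=\lfloor d/2\rfloor$. If $d$ is odd, add one coordinate on which $A=B=1$ and $c=0$. Put
$$a=\frac{\kappa-1}{\kappa+1},\qquad A=\frac1{1-a}\begin{pmatrix}I&-aU^\top\\-aU&I\end{pmatrix},\qquad B=\frac1{1-a}\begin{pmatrix}I&-aV\\-aV^\top&I\end{pmatrix}.$$
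Both matrices have eigenvalues $1$ and $\kappa$. Let $\rho=\big(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\big)^2$. Then $\rho+\rho^{-1}=4/a^2-2$. For $\kappa\ge4$,
$$e^{-5/\sqrt\kappa}\le\rho\le e^{-4/\sqrt\kappa},\qquad(1-\rho)^{-1}\le\sqrt\kappa .$$

Take $c$ to be a positive multiple of $(b,0)$, and write $z^\star=(x^\star,y^\star)$. The second block of the equation $(A+B)z^\star=c$ gives $y^\star=\frac a2(U+V^\top)x^\star$, so $\|y^\star\|\le\|x^\star\|$. The first block then says that $(\rho+\rho^{-1}-W-W^\top)x^\star$ is a fixed positive multiple of $b$. We may therefore scale $c$, independently of $U$ and $V$, so that
$$x^\star=\sum_{j\in\mathbb Z}\rho^{|j|}v_j .$$

Choose
$$N=\lceil\sqrt\kappa\rceil,\quad n=\Big\lfloor\frac{\sqrt\kappa\log(1/\varepsilon)}{10}\Big\rfloor,\quad J=n+N+\lceil\sqrt\kappa\log(\kappa/\varepsilon)\rceil,\quad\theta=\varepsilon .$$
Since $J=O(\sqrt\kappa\log(\kappa/\varepsilon))$, the first condition in (2) holds when $\kappa_0$ is large. Suppose the second holds too, and take an input on which the protocol succeeds and (3) holds for the first block $\hat x$ of the output.

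Split the series for $x^\star$ into blocks of $N$ terms. By (4),
$$\|x^\star\|\le2\sqrt{3N/2}\,/(1-e^{-4})\le3\sqrt N .$$
Success gives $\|\hat x-x^\star\|\le5\varepsilon\sqrt N$, and hence $\|\hat x\|\le4\sqrt N$. Let $g=\sum_{j=n}^{n+N-1}v_j$. By (3) and (4),
$$\langle x^\star,g\rangle\le\|\hat x-x^\star\|\|g\|+\varepsilon\|\hat x\|\le11\varepsilon N .$$

On the other hand, for $n\le j<n+N$,
$$\langle x^\star,v_j\rangle=\sum_{i\in\mathbb Z}\rho^{|j+i|}\langle b,v_{|i|}\rangle\ge\rho^j-2\theta-\frac{2\rho^{J-j}}{1-\rho}\ge e^{-5}\sqrt\varepsilon-4\varepsilon .$$
Thus $e^{-5}\sqrt\varepsilon\le15\varepsilon$, which is false for small $\varepsilon_0$.

It follows that $\ell/m>n/C-\log(J/\varepsilon)$. Since $\log(J/\varepsilon)=O(\log(\kappa/\varepsilon))$, the right side is at least $n/(2C)$ for large $\kappa_0$. ∎

**Proof of Lemma 9.** By (3), $\langle b,x^\circ\rangle\ge1-2\theta\ge1/2$.

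The squared coefficients of $x^\circ$ sum to at most $N$. So (4) gives $\|x^\circ\|^2\le3N/2$ and $\|z^\circ\|^2\le3N$.

The vector $(W-I)x^\circ$ has $2N$ consecutive coefficients equal to $\pm1/N$, so its squared norm is at most $3/N$. Since $Ez^\circ=(0,(W-I)x^\circ,x^\circ/N)$, we get $\|Ez^\circ\|^2\le9/(2N)$.

For the last claim, let $g=v_1+\dots+v_n$. Then $b-v_n=(W^\top-I)g$ and $\|g\|\le\sqrt{3n/2}$. Also $(W-I)\hat x=V(U\hat x-\hat y)+(V\hat y-\hat x)$ has norm at most $\sqrt2\|E\hat z\|$. Therefore
$$\langle b,\hat x\rangle=\langle v_n,\hat x\rangle+\langle g,(W-I)\hat x\rangle\le\frac{\|\hat x\|}N+\sqrt{3n}\,\|E\hat z\|\le3\sqrt n\,\|E\hat z\| .\qquad∎$$

**Proof of Theorem 10.** Let $m=\lfloor d/4\rfloor$, $N=\lfloor1/(5\varepsilon)\rfloor$ and $n=\lfloor N/1296\rfloor$. Take $M=E/3$, which is a contraction, and $c=4N^{-1/2}(b,0)$. Give Alice the first and third blocks of rows, give Bob the second, and pad with zeros. The minimizer's objective is
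$$P(z)=\max_{\|w\|\le1}f(z,w)=\tfrac13\|Ez\|-4N^{-1/2}\langle b,x\rangle .$$

With $J=2N$ and $\theta=1/N$, the first condition in (2) holds for small $\varepsilon$. Suppose the second holds too. On the event (3), Lemma 9 gives
$$P\Big(\frac{z^\circ}{2\sqrt N}\Big)\le-\frac1{2N},\qquad P(\hat z)\ge\Big(\frac13-12\sqrt{n/N}\Big)\|E\hat z\|\ge0 .$$
The point $z^\circ/(2\sqrt N)$ is feasible. So the gap is at least $1/(2N)>2\varepsilon$, which contradicts success.

Hence $\ell/m>n/C-\log(2N^2)=\Omega(1/\varepsilon)$. ∎

**Proof of Theorem 11.** Let $m$ be a power of two in $(K/16,K/8]$. Let $H$ be an orthogonal $m\times m$ matrix with entries $\pm1/\sqrt m$. Put
$$b=e_1,\qquad L=4\sqrt{\log m},\qquad N=\Big\lfloor\frac1{7\varepsilon\sqrt m}\Big\rfloor,\qquad n=\Big\lfloor\frac N{7000L^2}\Big\rfloor,$$
and let $\hat E=\operatorname{diag}(H,H,H)E$. The assumptions on $\varepsilon$ give $N\le K^{1/14}$ and $n=\Omega(\log^2K)$. With $J=2N$ and $\theta=1/N$, the first condition in (2) holds for large $K$. Suppose the second holds too.

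*Flatness.* If $u$ is uniform on the unit sphere of $\mathbb R^k$ and $\|w\|\le1$, then $\mathbb P(|\langle u,w\rangle|>r)\le2e^{-kr^2/2}$. So, with probability $1-o(1)$, all entries of $HU$ and $HV$, and hence of $\hat E$, are at most $L/\sqrt m$ in absolute value.

The law of $W$ is invariant under conjugation. Hence each of $x^\circ$ and $(W-I)x^\circ$ has a law invariant under the orthogonal maps that fix $b$. Such a vector $y$ is a multiple of $b$ plus a vector of uniform direction in $b^\perp$. With probability $1-o(1)$, it satisfies $\|Hy\|_\infty\le(1+L)\|y\|/\sqrt m$. On these events and (3), Lemma 9 gives
$$\|\hat Ez^\circ\|_\infty\le6L/\sqrt{Nm}.$$

*The game.* Index rows by $(i,s)\in[2m]\times\{\pm1\}$ and columns by $(k,t)\in[3m]\times\{\pm1\}$. Set
$$M_{(i,s),(k,t)}=s\Big(t\,\frac{\sqrt m}{2L}\hat E_{ki}-\frac8{\sqrt N}\mathbf 1\{i=1\}\Big).$$
On the flatness event, these entries lie in $[-1,1]$. Each party clips its entries to $[-1,1]$, so that the input is always valid.

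Alice knows $4m$ columns and Bob knows $2m$. Duplicate rows and columns to obtain a $K\times K$ game with the required split. Merging duplicates in the output preserves the gap.

For a row strategy $p$, let $z_i=p_{(i,+)}-p_{(i,-)}$. This maps the simplex onto the $\ell_1$ unit ball, and
$$\max_qp^\top Mq=P(z):=\frac{\sqrt m}{2L}\|\hat Ez\|_\infty-\frac8{\sqrt N}\langle b,x\rangle .$$

*The gap.* We have $P(z^\circ)\le3/\sqrt N-4/\sqrt N=-1/\sqrt N$ and $\|z^\circ\|_1\le3\sqrt{Nm}$. By homogeneity, the value of the game is at most
$$-\frac1{3N\sqrt m}\le-\frac{7\varepsilon}3 .$$
For the output $\hat z$, use $\|\hat E\hat z\|_\infty\ge\|E\hat z\|/\sqrt{3m}$ and Lemma 9:
$$P(\hat z)\ge\Big(\frac1{2\sqrt3L}-24\sqrt{n/N}\Big)\|E\hat z\|\ge0 .$$
So the output has gap at least $7\varepsilon/3$ in $M$.

Before running the protocol, each party may round its entries to multiples of $1/K$. The argument above still applies, and rounding changes any gap by at most $2/K<\varepsilon/3$. The protocol therefore fails with probability at least $9/10-o(1)$, a contradiction.

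We conclude that
$$\ell>m\big(n/C-\log(2N^2)\big)=\Omega(mn)=\Omega\Big(\frac{\sqrt K}{\varepsilon\log K}\Big).\qquad∎$$
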